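# Classification of non-degenerate unitary involutive solutions of the Yang–Baxter equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the non-degenerate unitary involutive solutions of the Yang–Baxter equation, in every dimension, up to unitary change of basis. More generally, we classify the unitary Drinfeld twists of every compact Lie group, or equivalently its ergodic actions of full multiplicity. The main step answers a question of Etingof and Gelaki: a reductive group with a minimal Hopf 2-cocycle is a finite extension of a torus. The proof reduces modulo $p$ and applies the pigeonhole principle to Frobenius twists.

## 1. Introduction

A *solution* is a finite-dimensional vector space $E$ with an operator $R$ on $E\otimes E$ such that
$$R^2=1,\qquad R_{12}R_{23}R_{12}=R_{23}R_{12}R_{23}.$$
Write $R(e_i\otimes e_j)=\sum R^{kl}_{ij}e_k\otimes e_l$. The solution is *non-degenerate* if the partial transpose
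$$R^\flat:E^*\otimes E\to E\otimes E^*,\qquad e^k\otimes e_i\mapsto\sum R^{kl}_{ij}\,e_l\otimes e^j$$
is invertible. Set-theoretic solutions are unitary, and for them this is the usual non-degeneracy.

Non-degenerate set-theoretic solutions are described by bijective 1-cocycles [ESS], or equivalently by braces [Ru]. Doikou and Smoktunowicz [DS, Do] expressed them as twists of the flip and studied the resulting spin chains. We determine which solutions exist when "set-theoretic" is weakened to "unitary".

### Previous results

- Lechner, Pennig and Wood [LPW] classified unitary solutions up to equivalence of the associated symmetric group representations. This equivalence is coarse: it identifies all non-degenerate set-theoretic solutions of a given size. Up to change of basis, a general classification of unitary Yang–Baxter operators is known only in dimension 2; see [GR].
- Twists of finite groups were classified by Movshev [Mo]. They come from subgroups *of central type*, that is, subgroups having a twisted group algebra that is a matrix algebra.
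- Unitary twists of a compact group correspond to its ergodic actions of full multiplicity [La, Wa]. Wassermann classified these for $SU(2)$ and $SU(3)$. Neshveyev and Yamashita [NY] solved the corresponding problem for $q$-deformations with $q\ne1$. The case $q=1$ is the obstacle they identify in Woronowicz's problem on quantum groups of $SU(n)$ type.
- Etingof and Gelaki asked whether a reductive group with a minimal Hopf 2-cocycle must have a torus as its identity component [EG1, Question 7.2]. Here a cocycle $J$ is *minimal* if the bilinear form $J_{21}^{-1}J$ on the coordinate ring is non-degenerate. In 2026 Gelaki [Ge] proved this for deformations of the trivial cocycle. He also classified the cocycles when the identity component is assumed to be a torus. The general question was left open.

### New results

**Theorem A.** *If a complex reductive group $H$ has a minimal Hopf 2-cocycle, then $H^0$ is a torus.*

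With [Ge], this classifies the minimal Hopf 2-cocycles on all reductive groups. To state the unitary classification we need a definition.

**Definition.** A *Stone–von Neumann group* is a Lie group $\Omega$ with countably many components and a distinguished central circle $S^1$, such that:

1. The identity component $\Omega^0$ is a compact torus.
2. $\Omega$ acts transitively on the set $\mathcal X$ of characters of $\Omega^0$ that restrict to the identity on $S^1$.
3. For $\chi\in\mathcal X$, the stabilizer $\Omega_\chi$ is a finite extension of $\Omega^0$. It has exactly one irreducible representation $M_\chi$ on which $\Omega^0$ acts by $\chi$.

Examples include circle extensions of finite groups of central type, and the Heisenberg extension of $T\times\widehat T$ for a torus $T$. A brace $(\widehat T,+,\circ)$ gives the example $(S^1\times T)\rtimes(\widehat T,\circ)$.

By Clifford theory, $M=\operatorname{Ind}_{\Omega_\chi}^\Omega M_\chi$ is irreducible, and every unitary representation in which $S^1$ acts by the identity character is a multiple of $M$.

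Let $G$ be a compact Lie group and $\rho:\Omega\to G$ a continuous homomorphism that is trivial on $S^1$. For $U\in\operatorname{Rep}G$, comparing weight spaces gives $U\otimes M\cong M^{\oplus\dim U}$. Hence
$$F_\rho(U)=\operatorname{Hom}_\Omega(M,U\otimes M)\subset U\otimes B(M),\qquad \xi\otimes\eta\mapsto\xi_{13}\eta_{23},$$
is a unitary fibre functor. Call $(\Omega,\rho)$ *reduced* if $\rho(\Omega)$ is closed and, for $N=\ker\rho$, both the centre of $N$ and the centralizer of $\Omega^0$ in $N$ equal $S^1$.

**Theorem B.** *Let $G$ be a compact Lie group. The map $(\Omega,\rho)\mapsto F_\rho$ is a bijection from reduced pairs to isomorphism classes of unitary fibre functors on $\operatorname{Rep}G$. Pairs are taken up to isomorphisms of $\Omega$ fixing $S^1$ and conjugation in $G$.*

*Moreover, if $G$ has an ergodic action of full multiplicity on a factor, then $G^0$ is a torus. In particular $SU(n)$ has no such action for any $n\ge2$.*

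**Theorem C.** *Every non-degenerate unitary solution is unitarily equivalent to*
$$E=F_\rho(V),\qquad R=F_\rho\bigl(v\otimes w\mapsto(-1)^{|v||w|}w\otimes v\bigr),$$
*where $V=V_+\oplus V_-$ is a graded Hilbert space and $\rho:\Omega\to U(V_+)\times U(V_-)$ is reduced. Every such triple $(\Omega,\rho,V)$ gives a non-degenerate unitary solution, and the solution determines the triple up to isomorphism.*

**Corollary D.** *In Theorems B and C the group $\rho(\Omega)$ is solvable. Every non-degenerate unitary solution is a limit of solutions for which $\rho(\Omega)$ is a finite group of central type.*

Non-degeneracy cannot be dropped. Any unitary $\theta:E_1\otimes E_2\to E_2\otimes E_1$, extended by $\theta^{-1}$ and by the identity on each $E_i\otimes E_i$, is a solution on $E_1\oplus E_2$. We do not treat ergodic actions whose multiplicity is not full.

Sections 2–6 prove Theorem A, and Sections 7–9 prove the other statements. Section 10 applies them to spin chains.

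## 2. Galois objects and slices

Let $G$ be an affine group scheme of finite type over a field $k$. A *fibre functor* is an exact faithful linear monoidal functor $F:\operatorname{Rep}G\to\mathrm{Vec}_k$, not necessarily symmetric. It is *classical* if it preserves dimensions. A Hopf 2-cocycle is a monoidal structure on the forgetful functor, so it defines a classical fibre functor.

A *Galois object* is a nonzero $G$-algebra $A$ for which the map
$$A\otimes A\to A\otimes\mathcal O(G),\qquad a\otimes b\mapsto\bigl(g\mapsto a\,g(b)\bigr)\tag{1}$$
is bijective. By Ulbrich's theorem [Ul], fibre functors correspond to Galois objects through
$$F_A(U)=(U\otimes A)^G,\qquad \xi\otimes\eta\mapsto\xi\eta:=\xi_{13}\eta_{23}.$$
We have $A^G=k$, and multiplication $F_A(U)\otimes A\to U\otimes A$ is bijective. The entries of the elements of the spaces $F_A(U)$ span $A$.

If $G$ is finite, then $\dim A=\dim\mathcal O(G)$ and $F_A$ is classical. In this case, writing $kG=\mathcal O(G)^*$, the map
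$$A\otimes kG\to\operatorname{End}_k(A),\qquad a\otimes h\mapsto(b\mapsto a\,h(b))\tag{2}$$
is bijective, since it is a transpose of (1).

Let $F=F_A$, and let $c_{U,X}:F(U)\otimes F(X)\to F(X)\otimes F(U)$ be the image of the flip. Given a basis $(\eta_i)$ of $F(X)$, define the *slices* $L^X_{ji}$ by
$$c_{U,X}(\xi\otimes\eta_i)=\sum_j\eta_j\otimes L^X_{ji}\xi .$$
Equivalently, in $U\otimes X\otimes A$,
$$\xi\,\eta_i=\sum_j\eta_j\,(L^X_{ji}\xi).\tag{3}$$
Slices are natural in $U$. They generate an algebra $\mathcal L$ acting on every $F(U)$.

Slices of $X\otimes X'$ are products of slices of $X$ and $X'$. Slices of a subquotient of $X$ are linear combinations of slices of $X$. So if $V$ is a faithful representation, $\mathcal L$ is generated by the finitely many slices of $V$ and $V^*$.

**Lemma 1.** *Linear maps $\varphi:F(U)\to F(U')$ correspond to matrices $z\in(\operatorname{Hom}(U,U')\otimes A)^G$ by $\varphi(\xi)=z\xi$. The map $\varphi$ is $\mathcal L$-linear if and only if the entries of $z$ are central. In particular, if $Z(A)=k$, then*
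$$\operatorname{Hom}_{\mathcal L}(F(U),F(U'))=\operatorname{Hom}_G(U,U').$$

*Proof.* The first statement follows from $F(U)\otimes A\cong U\otimes A$. Multiplying (3) by $z$, and also applying (3) to $z\xi$, gives
$$\sum_j z\eta_j(L_{ji}\xi)=\sum_j\eta_j\,L_{ji}(z\xi).$$
If $z$ is central, this says that $\varphi L_{ji}=L_{ji}\varphi$. Conversely, if $\varphi$ commutes with the slices, it says that $\sum_j(z\eta_j-\eta_jz)L_{ji}\xi=0$. Since $c_{U,X}$ is onto, $(z\eta-\eta z)\xi=0$ for all $\eta$ and $\xi$. The elements $\xi$ generate $U\otimes A$ as a right $A$-module, so $z\eta=\eta z$. Hence $z$ is central. ∎

**Lemma 2.** *Let $K\subset G$ be a closed subgroup scheme with $G/K$ affine, and let $\mathcal O(G/K)\to Z(A)$ be an equivariant unital homomorphism. Let $\mathfrak m$ be the ideal of the base point $x_0$. Then $B=A/\mathfrak mA$ is a Galois object for $K$, and $F_A\cong F_B\circ\operatorname{Res}$.*

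*Proof.* Taking the fibre at $x_0$ is an equivalence from equivariant quasi-coherent sheaves on $G/K$ to $K$-modules. So $(U\otimes A)^G\to(U\otimes B)^K$ is bijective. It is compatible with products, and it shows that $B\neq0$.

Now reduce (1) modulo $\mathfrak m$ in both tensor factors. On the right-hand side this is restriction to the subscheme $\{(x,g):x=g^{-1}x=x_0\}=\{x_0\}\times K$ of $G/K\times G$. The result is the bijection $B\otimes B\to B\otimes\mathcal O(K)$. ∎

## 3. From solutions to fibre functors

Let $\mathcal{OB}$ be the oriented Brauer category. By [BCNR, Theorem 1.1], it is generated as a linear monoidal category by a cup, a cap and a crossing. The relations are the zigzag identities, the involutive braid relations and the invertibility of the sideways crossing.

A non-degenerate solution therefore defines a monoidal functor $\Phi:\mathcal{OB}\to\mathrm{Vec}_k$. It sends the two generating objects to $E$ and $E^*$, the cup and cap to the standard ones, and the crossing to $R$. The image of any diagram is a matrix whose entries are universal integer polynomials in the entries of $R$ and $(R^\flat)^{-1}$.

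Suppose that $\operatorname{char}k=0$ or $\operatorname{char}k>n+1$. Say that a non-degenerate solution has *type $GL_n$* if the antisymmetrizing idempotent $a_i$ has rank $\binom ni$ on $E^{\otimes i}$ for $1\le i\le n+1$. Let $V=k^n$. For every classical fibre functor $F$ on $\operatorname{Rep}GL_n$, the solution $(F(V),c_{V,V})$ has type $GL_n$.

**Proposition 3.** *Every solution of type $GL_n$ comes from a classical fibre functor on $\operatorname{Rep}GL_n$ that agrees with $\Phi$ on mixed tensor powers of $V$.*

*Proof.* Let $\delta$ be the value of a loop. Closing the last strand of $a_{n+1}$ gives $\frac{\delta-n}{n+1}a_n$, so $\delta=n$. By the fundamental theorems of invariant theory [DP], the morphisms between mixed tensor powers of $V$ are those of $\mathcal{OB}$ modulo the relations $\delta=n$ and $a_{n+1}=0$. So $\Phi$ is defined on the category $\mathcal T$ of direct summands of sums of mixed tensor powers.

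Since $\mathcal T$ contains $\wedge^iV$ and $\det^{-1}$, it is the category of all tilting modules [Ja, II.E]. Its split Grothendieck ring is the character ring, which these objects generate. Hence $\Phi$ preserves dimensions.

*$\Phi$ preserves ranks of morphisms.* This is clear in characteristic 0. In characteristic $p$ we use the splitting property of Steinberg modules, as in [CEH]. Let $f$ be a morphism in $\mathcal T$. By Kempf vanishing and duality, any finite-dimensional module becomes tilting after tensoring with the Steinberg module $\mathrm{St}_r$, for $r$ large. So the kernel, image and cokernel of $f\otimes1_{\mathrm{St}_r}$ are tilting for large $r$. Extensions between tilting modules split. Therefore
$$\operatorname{rk}\Phi(f)\cdot\dim\mathrm{St}_r=\operatorname{rk}\Phi(f\otimes1)=\dim\Phi(\operatorname{im}f\otimes\mathrm{St}_r)=\operatorname{rk}f\cdot\dim\mathrm{St}_r .$$

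*The Galois object.* Let $A$ be the coend $\int^{W\in\mathcal T}W^*\otimes\Phi(W)$. It is a $GL_n$-algebra, spanned by the entries of the universal matrices $\theta_W\in\operatorname{Hom}(\Phi(W),W)\otimes A$. These matrices are invertible by rigidity, and $g(\theta_W)=g_W^{-1}\theta_W$.

The same coend for the forgetful functor is $\mathcal O(GL_n)$, because a monoidal automorphism of that functor is determined by its value on $V$. So we may define a left $A$-linear map $A\otimes\mathcal O(GL_n)\to A\otimes A$ by
$$1\otimes(g_W)_{ij}\mapsto\sum_l(\theta_W)_{il}\otimes(\theta_W^{-1})_{lj}.$$
It is inverse to (1).

We must check that $A\ne0$. A relation $1=0$ would involve finitely many objects. Their direct sum gives $W\in\mathcal T$ and morphisms $\iota:\mathbf 1\to W$ and $\epsilon:W\to\mathbf 1$ with $\epsilon\iota=1$, such that $\epsilon\otimes\Phi(\iota)$ vanishes in $W^*\otimes_D\Phi(W)$, where $D=\operatorname{End}_{GL_n}(W)$. Regard $W^*$ and $D$ as trivial modules, and consider the following morphisms of $\mathcal T$:
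$$f:W^*\otimes D\otimes W\to W^*\otimes W,\quad \alpha\otimes h\otimes w\mapsto\alpha h\otimes w-\alpha\otimes hw,$$
$$j=\epsilon\otimes\iota:\mathbf 1\to W^*\otimes W.$$
The vanishing says that $\operatorname{rk}\Phi(f,j)=\operatorname{rk}\Phi(f)$. But the evaluation pairing kills $\operatorname{im}f$ and does not kill $\operatorname{im}j$, so $\operatorname{rk}(f,j)=\operatorname{rk}f+1$. This contradicts preservation of ranks.

Thus $A$ is a Galois object. The monoidal transformation $\theta:\Phi\to F_A|_{\mathcal T}$ is an isomorphism because $\mathcal T$ is rigid. Tilting modules span the Grothendieck group, so $F_A$ is classical. ∎

## 4. Finite fields

The following is the central observation of the paper.

**Theorem 4.** *Let $F$ be a classical fibre functor on $\operatorname{Rep}GL_n$ over $\mathbb F_q$, and let $k=\overline{\mathbb F}_q$. Over $k$ we have $F\cong F_B\circ\operatorname{Res}$, where $K\subset GL_n$ is a finite subgroup scheme and $B\cong M_d(k)$ is a Galois object for $K$.*

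*Proof.* Write $F=F_A$. Let $\sigma$ be the endomorphism of $GL_n$ that raises all entries to the power $q$, and let $V^{(a)}$ be the pullback of $V$ by $\sigma^a$.

Each $F(V^{(a)})$ is an $n$-dimensional module over the finitely generated $\mathbb F_q$-algebra $\mathcal L$. There are only finitely many such modules up to isomorphism. So $F(V^{(a)})\cong F(V^{(b)})$ for some $a<b$. Lemma 1 gives a matrix $z\in GL_n(Z(A))$ with
$$g(z)=\sigma^b(g)^{-1}z\,\sigma^a(g).$$

Extend scalars to $k$. Let $Y$ be the variety $GL_n$ with the action $g\cdot y=\sigma^b(g)\,y\,\sigma^a(g)^{-1}$. The matrix $z$ defines an equivariant homomorphism $\mathcal O(Y)\to Z(A)$. By Lang's theorem the action on $Y(k)$ is transitive. As $Y$ is smooth, $Y=GL_n/K$, and $K$ is finite by comparing dimensions. Lemma 2 gives a Galois object $B$ for $K$ that induces $F$.

It remains to shrink $K$ so that $B$ becomes a matrix algebra. By (2), $B$ has no proper nonzero $K$-stable ideal. Take an irreducible representation $\pi:B\to M_d(k)$. The homomorphism
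$$B\to M_d(\mathcal O(K)),\qquad b\mapsto\bigl(g\mapsto\pi(g(b))\bigr)$$
has $K$-stable kernel, so it is injective. Hence $B$ has a faithful module whose composition factors are translates of $\pi$. All simple $B$-modules therefore have dimension $d$.

Lifting matrix units from $B/\operatorname{rad}B$ gives $B=M_d(k)\otimes C$. The centralizer of a unital copy of $M_d(k)$ in $M_d(\mathcal O(K))$ is $\mathcal O(K)$, by dimension. So $C$ is commutative and equals $Z(B)$. It has no proper nonzero $K$-stable ideal, so $\operatorname{Spec}C$ is a single orbit $K/K'$. A second application of Lemma 2 replaces $(K,B)$ by $(K',M_d(k))$. ∎

## 5. Finite group schemes in large characteristic

We use three facts about algebraically closed fields $k$ whose characteristic $p$ is large in terms of $n$.

**(a)** The scheme-theoretic normalizer in $GL_n$ of any subspace of $\mathfrak{gl}_n$ is smooth. Indeed, the locus where this fails is a constructible subset of the Grassmannians over $\mathbb Z$. By Cartier's theorem it has no point of characteristic 0.

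**(b)** If a Lie subalgebra $\mathfrak k\subset\mathfrak{gl}_n$ acts semisimply on $k^n$, then $\mathfrak s=[\mathfrak k,\mathfrak k]$ is perfect, its Killing form is non-degenerate, and $H^2(\mathfrak s,k)=0$. For fixed $n$ this is a first-order statement that holds over $\mathbb C$, so the Lefschetz principle applies.

**(c)** (Larsen–Pink [LP, Theorem 0.2].) There is a constant $\nu(n)$ such that every finite group $\Gamma\subset GL_n(k)$ has normal subgroups $\Gamma_3\subset\Gamma_2\subset\Gamma_1$ with the following properties:

- $[\Gamma:\Gamma_1]\le\nu(n)$;
- $\Gamma_1/\Gamma_2$ is a product of finite simple groups of Lie type in characteristic $p$;
- $\Gamma_2/\Gamma_3$ is abelian of order prime to $p$;
- $\Gamma_3$ is a $p$-group.

Fix $p_0(n)\ge\max(n+1,\ n!^2,\ \nu(n))$ such that (a) and (b) hold for $p>p_0(n)$.

**Proposition 5.** *Let $p>p_0(n)$, and let $K\subset GL_n$ be a finite subgroup scheme with a Galois object $B\cong M_d(k)$. Suppose that $V=k^n$ is a semisimple $K$-module. Then $K$ is a finite group of order prime to $p$, and it has an abelian normal subgroup of index at most $\nu(n)$.*

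*Proof.* Let $\mathfrak k=\operatorname{Lie}K$. Its restricted enveloping algebra embeds in $kK$, and hence in $\operatorname{End}B$ by (2). Every derivation of $B$ is inner.

*Step 1: $\mathfrak k$ acts semisimply on $V$.* The $\mathfrak k$-socle of $V$ is stable under the $k$-points of the normalizer of $\mathfrak k$. By (a) it is stable under the whole normalizer, and so under $K$. A $K$-stable complement has zero $\mathfrak k$-socle, so it is zero.

*Step 2: $\mathfrak k$ is abelian.* Let $\mathfrak s=[\mathfrak k,\mathfrak k]$ and $\widehat{\mathfrak s}=\{b\in B:\operatorname{ad}b\in\mathfrak s\}$. Then $\widehat{\mathfrak s}$ is a central extension of $\mathfrak s$ by $k$. By (b), $[\widehat{\mathfrak s},\widehat{\mathfrak s}]$ maps isomorphically onto $\mathfrak s$. The inverse is a $K$-equivariant map $\mu:\mathfrak s\to B$ with $x(b)=[\mu(x),b]$.

Let $(x_i)$ be an orthonormal basis of $\mathfrak s$ for the Killing form. The element $\gamma=\sum\mu(x_i)^2$ lies in $B^K=k$. So for every $b\in B$,
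$$\sum_i x_i^2(b)-2\sum_i\mu(x_i)\,x_i(b)=b\gamma-\gamma b=0 .$$
If $\mathfrak s\ne0$, the elements $\sum x_i^2,x_1,x_2,\dots$ of $kK$ are linearly independent by the restricted PBW theorem. The identity then contradicts (2). So $\mathfrak s=0$.

*Step 3: $\mathbb Z/p$ is not a composition factor of $\Gamma=K(k)$.* By Steps 1 and 2, $\mathfrak k$ is diagonalizable. So $K^0$ contains no copy of $\alpha_p$, and it is a diagonalizable group scheme [DG, IV, §3].

We have $K=K^0\rtimes\Gamma$. The group $\Gamma$ permutes the weights of $K^0$ on $V$, and these generate the character group of $K^0$. So if $\Gamma_0$ is the centralizer of $K^0$ in $\Gamma$, the quotient $\Gamma/\Gamma_0$ embeds in $S_n$.

Since $p>n$, the group $\Gamma_3$ of (c) lies in $\Gamma_0$, so it is normal in $K$. Thus $V^{\Gamma_3}$ is a $K$-submodule. A complement has no nonzero vector fixed by the $p$-group $\Gamma_3$, so it is zero. Hence $\Gamma_3=1$, and the claim follows from (c).

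*Step 4: $\mathfrak k=0$.* Otherwise there is a nonzero $x\in\mathfrak k$ with $x^p=x$. Write $x=\operatorname{ad}b$. Then $b^p-b$ is a scalar, and after adding a scalar to $b$ we have $b^p=b$.

The group scheme $K^0\Gamma_0$ fixes $x$. So its points send $b$ to $b+t$, where $t$ is a scalar with $t^p=t$. This defines a homomorphism $K^0\Gamma_0\to\mathbb Z/p$. It is trivial, by the connectedness of $K^0$ and Step 3.

Hence $b$ lies in the algebra $B^{K^0\Gamma_0}\cong F_B(\mathcal O(\Gamma/\Gamma_0))$, which has dimension at most $n!$. The powers of $\operatorname{ad}b$ therefore span a space of dimension at most $n!^2<p$. But $1,x,\dots,x^{p-1}$ are linearly independent in $\operatorname{End}B$, a contradiction.

*Step 5.* Now $K=\Gamma$ is a finite group, and each $g\in K$ acts as $\operatorname{Ad}u_g$ for some $u_g\in B$. If $\sum t_gu_g^{-1}=0$, then $\sum t_gu_g^{-1}\otimes g$ lies in the kernel of (2), so all $t_g=0$. Thus $B=\bigoplus ku_g$ is a twisted group algebra.

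Let $\Sigma$ be a Sylow $p$-subgroup. Since $H^2(\Sigma,k^\times)=0$, the $u_g$ with $g\in\Sigma$ span a copy of $k\Sigma$, over which $B$ is free. The direct summand $k^d$ of $B$ is then also free over $k\Sigma$. So $|\Sigma|^2$ divides $d^2=|K|$, which forces $\Sigma=1$. The last assertion follows from (c). ∎

## 6. Proof of Theorem A

For the fibre functor of a cocycle $J$ on $H$, the slices span the functionals $(J_{21}^{-1}J)(\,\cdot\,,a)$ with $a\in\mathcal O(H)$. If $J$ is minimal, these functionals separate the elements of $\mathcal O(H)$. They then span $\operatorname{End}U$ for every irreducible $U$. So Theorem A follows from the next statement.

**Theorem 6.** *Let $H$ be a complex reductive group and $F$ a classical fibre functor on $\operatorname{Rep}H$. Suppose that $F(U)$ is an irreducible $\mathcal L$-module for every irreducible $U$. Then $H^0$ is a torus.*

*Proof.* Embed $H$ in $GL_n=GL(V)$. We show that every irreducible representation $U$ of $H$ has dimension at most $\nu(n)$. This suffices, since a connected reductive group other than a torus has irreducible representations of unbounded dimension.

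The solution $E=F(V)$, $R=c_{V,V}$ has type $GL_n$, and $E$ is a direct sum of irreducible $\mathcal L$-modules $E_i$. Embed $U$ in a mixed tensor power $W$ of $V$. Then $F(U)$ is an irreducible $\mathcal L$-submodule of $\Phi(W)$.

Choose a basis of $E$ adapted to the $E_i$ and a basis of $\Phi(W)$ adapted to $F(U)$. By Burnside's theorem, every matrix unit of each $E_i$ and of $F(U)$ is a noncommutative polynomial in the slices of $V$ and $V^*$. Let $S\subset\mathbb C$ be the ring generated by:

- the entries of $R$ and $(R^\flat)^{-1}$;
- the entries of the two changes of basis and of their inverses;
- the coefficients of these finitely many polynomials;
- the number $1/p_0(n)!$.

Reduce modulo a maximal ideal of $S$. The residue field is finite, of characteristic $p>p_0(n)$. Idempotent matrices over the domain $S$ keep their rank, so the reduced solution has type $GL_n$. The reductions of the $E_i$ and of $F(U)$ are absolutely irreducible under the reduced slices.

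By Proposition 3 and Theorem 4, over the algebraic closure the reduced solution comes from a finite group scheme $K\subset GL_n$ with a Galois object $B\cong M_d(k)$. Its algebra $\mathcal L$ is generated by the reduced slices of $V$ and $V^*$.

By Lemma 1, the projections onto the reduced $E_i$ come from $K$-endomorphisms of $k^n$. The corresponding summands of $k^n$ are irreducible, because a proper nonzero $K$-submodule would give a proper nonzero $\mathcal L$-submodule. So $k^n$ is a semisimple $K$-module.

By Proposition 5, every $K$-module is a direct sum of modules of dimension at most $\nu(n)$. Hence the reduction of $\Phi(W)$ is a direct sum of $\mathcal L$-modules of dimension at most $\nu(n)$. It contains an irreducible submodule of dimension $\dim U$. So $\dim U\le\nu(n)$. ∎

## 7. Proof of Theorem B

We use the following standard facts [HLS, La, Wa, NT].

- Unitary fibre functors on $\operatorname{Rep}G$ are classical. They correspond to ergodic actions of full multiplicity on von Neumann algebras $\mathcal M$, through $F(U)=(U\otimes\mathcal M)^G$.
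- The $G$-finite vectors of $\mathcal M$ form the Galois object of $F$, and the invariant state $\tau$ is a trace.
- Such an action is induced from an ergodic action of full multiplicity of a closed subgroup $K$ on a factor. The centre of $\mathcal M$ is $L^\infty(G/K)$, and the inducing action is unique up to conjugation in $G$.

So we must match reduced pairs with ergodic actions $(K,\mathcal M)$ of full multiplicity on factors. Steps 2–4 are a unitary counterpart of the analysis in [Ge].

**Step 1: $T=K^0$ is a torus.** The image of $\mathcal L$ in $\operatorname{End}F(U)$ is a $*$-algebra. Indeed, the matrix $(L^X_{ji})$ is unitary, and its inverse is a polynomial in it. Since $\mathcal M$ is a factor, Lemma 1 shows that the commutant of this image is $\operatorname{End}_K(U)$. So $F(U)$ is irreducible whenever $U$ is. Now apply Theorem 6 to the complexification of $K$.

**Step 2: a reduced pair gives an action on a factor.** Let $\pi$ be the representation of $\Omega$ on $M$, and put $K=\rho(\Omega)$. Since $N\cap\Omega^0=S^1$, the map $\rho$ identifies $\Omega^0/S^1$ with $T=K^0$.

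For $x\in N$ and $t\in\Omega^0$ we have $txt^{-1}=\lambda_x(t)x$ with $\lambda_x\in\widehat T$. The homomorphism $x\mapsto\lambda_x$ has kernel $S^1$. It follows that $\pi$ is injective on $N$, and that the $T$-eigenvectors in $\pi(N)''$ are exactly the multiples of the operators $\pi(x)$.

The centre of $\pi(N)''$ is generated by eigenvectors, and the centre of $N$ is $S^1$. So $\mathcal M=\pi(N)'$ is a factor. The group $K=\Omega/N$ acts on it, and for $U\in\operatorname{Rep}K$,
$$(U\otimes\mathcal M)^K=\operatorname{Hom}_\Omega(M,U\otimes M).\tag{4}$$
Thus $(K,\mathcal M)$ is the action on a factor attached to $F_\rho$.

**Step 3: every action on a factor arises in this way.** Let $(K,\mathcal M)$ be given. By full multiplicity, $K$ acts faithfully and $\mathcal M^T$ is finite-dimensional. Choose a minimal projection $f\in\mathcal M^T$. Put $M=L^2(\mathcal M,\tau)f$, with the left action of $\mathcal M$ and the natural representation of $T$.

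Let $\Omega^0=S^1\cdot T\subset U(M)$. Let $\Omega$ be the group of unitaries $u$ on $M$ that normalize $\Omega^0$ and for which $\operatorname{Ad}u$ acts on $\mathcal M$ as an element $\rho(u)$ of $K$. Give $\Omega$ the topology in which $\Omega^0$ is open.

*The map $\rho$ is onto.* Let $g\in K$. As $\mathcal M$ is a factor, $g(f)\mathcal Mf$ contains a nonzero $T$-eigenvector $v$. By the minimality of $f$ we can scale $v$ so that $v^*v=f$ and $vv^*=g(f)$. The unitary $y\mapsto g(y)v$ lies in $\Omega$ and maps to $g$.

*The kernel.* The group $N=\ker\rho$ consists of the unitary $T$-eigenvectors in the factor $\mathcal M'=(f\mathcal Mf)^{\mathrm{op}}$. The torus acts ergodically on this factor, so each nonzero eigenspace is spanned by one unitary. Hence $N/S^1$ is countable and $N'=\mathcal M$. Also, the centre of $N$ and the centralizer of $\Omega^0$ in $N$ both equal $S^1$.

In particular (4) holds, and $M$ is irreducible. Since $F(U)\mathcal M=U\otimes\mathcal M$, the representation $U\otimes M$ is a multiple of $M$ for every $U\in\operatorname{Rep}K$.

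*Condition 2 of the definition.* The weights of $M$ form one $\Omega$-orbit in $\mathcal X$. This orbit is stable under adding the weights of any $U$. Every character of $T$ occurs in some $U$, so the orbit is all of $\mathcal X$.

*Condition 3.* The group $N/S^1$ acts freely on $\mathcal X$, so $\Omega_\chi/\Omega^0$ embeds in the finite group $K/T$. The weight space $M_\chi$ is irreducible under $\Omega_\chi$. Taking $U=\mathbb C[K/T]$ shows that $\mathbb C[\Omega_\chi/\Omega^0]\otimes M_\chi$ is a multiple of $M_\chi$. This representation is induced from a multiple of $\chi$, so it contains every irreducible representation of $\Omega_\chi$ lying over $\chi$. Hence $M_\chi$ is the only one.

**Step 4: uniqueness.** Take a reduced pair with associated action $(K,\mathcal M)$, and let $f$ be any minimal projection of $\mathcal M^T$. Choose a splitting $\Omega^0=S^1\times T$.

The space $fM$ is nonzero because $\mathcal M$ acts faithfully, so it contains a unit weight vector $m$. After changing the splitting by a character, $m$ is fixed by $T$. Its vector state is $T$-invariant and supported on $f$. Since $T$ acts ergodically on $f\mathcal Mf$, this state is $\tau(f\cdot f)/\tau(f)$.

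The joint commutant of $\mathcal M$ and $T$ is $(\pi(N)'')^T=\mathbb C$, so $m$ is cyclic for $\mathcal M$. Thus $M\cong L^2(\mathcal M,\tau)f$, compatibly with $\mathcal M$ and $T$.

Now $\pi$ maps $\Omega$ into the group built in Step 3, compatibly with the two surjections onto $K$. By Step 2 it is bijective on their kernels. So it is an isomorphism, and the pair is determined by $(K,\mathcal M)$. ∎

## 8. Proof of Theorem C

For an operator $Y$ on $E$, write $Y_1=Y\otimes1$ and $Y_2=1\otimes Y$.

**Lemma 7.** *Let $(E,R)$ be a non-degenerate unitary solution. Then $Q=\operatorname{tr}_2R$ is a self-adjoint involution, $RQ_1=Q_2R$, and $R^\flat$ is unitary.*

*Proof.* Let $n=\dim E$, and note that $R=R^*$. Under $\Phi$, the oppositely oriented cap becomes $v\otimes\alpha\mapsto\alpha(Qv)$ for some invertible operator $Q$. We use this as the definition of $Q$ and show that it equals $\operatorname{tr}_2R$.

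In $\mathcal{OB}$ both curls are trivial, and the two sideways crossings are mutually inverse. In coordinates these relations read
$$\operatorname{tr}_2(Q_2R)=1=\operatorname{tr}_1(Q_1^{-1}R),\tag{5}$$
$$\operatorname{tr}_2(Q_2RY_1R)=\operatorname{tr}(QY)\,1\qquad(Y\in\operatorname{End}E).\tag{6}$$

Taking the trace of (6) gives $\operatorname{tr}_2(RQ_2R)=nQ$. So $Q_1$ is the Hilbert–Schmidt orthogonal projection of $RQ_2R$ onto $\operatorname{End}E\otimes1$. The two operators have the same norm, hence $RQ_2R=Q_1$.

Now (5) gives $\operatorname{tr}_2R=Q^{-1}$ and $\operatorname{tr}_1R=Q$. So $Q$ is self-adjoint, and
$$\operatorname{tr}Q^{j-1}=\operatorname{tr}(RQ_1^j)=\operatorname{tr}(RQ_2^j)=\operatorname{tr}Q^{j+1}.$$
Therefore $\operatorname{tr}(Q^2-1)^2=0$, and $Q^2=1$. Finally, (6) becomes $\operatorname{tr}_2(RY_1R)=\operatorname{tr}(Y)1$, which says that $R^\flat$ is an isometry. ∎

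*Proof of Theorem C.* Suppose first that $Q=1$. By Lemma 7, $\Phi$ preserves adjoints. A permutation with $j$ cycles has trace $n^j$ on the tensor power of $E$, so $R$ has type $GL_n$. Hence $\Phi$ is a unitary fibre functor on $\operatorname{Rep}U(n)$.

Conversely, a unitary fibre functor on $\operatorname{Rep}U(n)$ is determined by the solution $c_{V,V}$. For this solution $\operatorname{tr}Q$ is the loop value $n$, so $Q=1$. Thus solutions with $Q=1$ correspond to unitary fibre functors on $\operatorname{Rep}U(n)$. By Theorem B they correspond to reduced representations $\rho:\Omega\to U(V)$.

In general, let $E_\pm$ be the eigenspaces of $Q$. Change the sign of $R$ on $E_-\otimes E_-$ to obtain $R'$. Since $RQ_1=Q_2R$, this is again a non-degenerate unitary solution, and $\operatorname{tr}_2R'=1$. The construction is reversible. So the solutions $R$ correspond to pairs $(R',Q)$, where $\operatorname{tr}_2R'=1$ and $Q$ is a self-adjoint involution with $R'Q_1=Q_2R'$.

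The last relation says that $Q$ commutes with the slices of $V$. It implies the same for $V^*$, because $c_{V,V^*}=(R'^\flat)^{-1}$. Apply Lemma 1 to the action of $\rho(\Omega)$ on its factor. It shows that these operators $Q$ correspond exactly to the $\Omega$-invariant orthogonal gradings $V=V_+\oplus V_-$. Under this correspondence $R$ is the image of the signed flip. ∎

**The brace case.** Suppose that $\Omega_\chi=\Omega^0$ and $V_-=0$. Then $\Omega/\Omega^0$ acts simply transitively on $\mathcal X$ by affine maps, which makes $\widehat T$ a brace.

Fix a unit vector $m\in M_\chi$ and elements $s_a\in\Omega$ with $s_am\in M_{\chi-a}$. Define the brace product and the phases $\psi$ by $s_bs_am=\psi(b,a)s_{b\circ a}m$. Evaluation at $m$ identifies $F_\rho(V)$ with $V$. If $P$ is the flip, then
$$R=\mathcal J^{-1}P\mathcal J,\qquad \mathcal J(v\otimes w)=\psi(b,a)\,\rho(s_b)v\otimes w$$
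for $v$ and $w$ of weights $a$ and $b$. This is the brace formula with phases, applied to a linear representation. In the general case there is also a finite stabilizer of central type.

## 9. Proof of Corollary D

Let $(\Omega,\rho)$ be reduced, and put $K=\rho(\Omega)$ and $T=K^0$. Fix $\chi\in\mathcal X$. The map $\kappa(s)=s\chi-\chi$ is a 1-cocycle $\Omega\to\widehat T$. For a $K$-invariant skew-symmetric map $\beta:\widehat T\otimes\mathbb R\to\operatorname{Lie}T$, define
$$\rho_\beta(s)=\exp(\beta\kappa(s))\,\rho(s).$$
This is a homomorphism onto $K$ that agrees with $\rho$ on $\Omega_\chi$. So the space $F_{\rho_\beta}(U)=\operatorname{Hom}_{\Omega_\chi}(M_\chi,U\otimes M)$ does not depend on $\beta$, and the monoidal structure depends continuously on $\beta$.

The kernel $N_\beta$ consists of the products $xt$, where $x\in N$ and $t\in\Omega^0$ lies over $\exp(-\beta\kappa(x))$. The map $\kappa$ identifies $N_\beta/S^1$ with a subgroup $\Lambda\subset\widehat T$ that does not depend on $\beta$. It has finite index, because $N\Omega^0$ has finite index in $\Omega$. The commutator pairing of $N_\beta$ is
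$$\omega_\beta(\lambda,\lambda')=\omega_0(\lambda,\lambda')\,e^{2i\langle\lambda,\beta\lambda'\rangle}.$$

The $K$-invariant alternating bicharacters of $\Lambda$ form a compact abelian Lie group, and the $\omega_\beta$ fill the component of $\omega_0$. Torsion points are dense in such a group. So $\omega_\beta$ has finite order for some arbitrarily small $\beta$.

For such $\beta$, the centre of $\pi(N_\beta)'$ is generated by one $T$-eigenvector for each element of the radical of $\omega_\beta$. This radical has finite index in $\widehat T$. Write the centre as $L^\infty(K/K_\beta)$. Then $T$ acts transitively on $K/K_\beta$ with finite stabilizer. So $K_\beta$ is finite and $K=K_\beta T$.

The group $K_\beta$ acts ergodically with full multiplicity on a matrix algebra. As in Step 5 of Proposition 5, that algebra is a twisted group algebra of $K_\beta$. So $K_\beta$ is of central type, and it is solvable by the Howlett–Isaacs theorem [HI]. Hence $K$ is solvable. Letting $\beta\to0$ gives the approximation. ∎

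## 10. The periodic spin chains

The periodic chain considered in [DS] has transfer matrix
$$t(\lambda)=\operatorname{tr}_0\mathbf R_{0\ell}(\lambda)\cdots\mathbf R_{01}(\lambda),\qquad \mathbf R(\lambda)=P(\lambda R+1).$$
Suppose that $R$ comes from a finite group $K\subset U(V)$ of central type, with Galois object $A=\bigoplus\mathbb Cu_g$ and $V_-=0$. By Corollary D, such solutions are dense among the non-degenerate unitary solutions with $\operatorname{tr}_2R=1$. They include the solutions given by finite braces [EG2].

Let $t_g(\lambda)=\operatorname{tr}_0\,g_0(\lambda+P_{0\ell})\cdots(\lambda+P_{01})$ be the transfer matrix of the ordinary Heisenberg chain with twist $g$.

**Proposition 8.** *The operator $t(\lambda)$ is unitarily equivalent to the direct sum, over conjugacy classes $[g]$ of $K$, of the operators $t_g(\lambda)$ on $(V^{\otimes\ell}\otimes\mathbb Cu_g)^{C_K(g)}$.*

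*Proof.* Let $U=V^{\otimes\ell}$. The spaces in the statement add up to $(U\otimes A)^K=E^{\otimes\ell}$. Consider the morphism
$$Y=(\lambda P_{\ell-1,\ell}+1)\cdots(\lambda P_{01}+1):V\otimes U\to U\otimes V,$$
with entries $Y_{ba}\in\operatorname{End}U$. Then $t(\lambda)$ is obtained from $F(Y)$ by contracting the first input with the last output.

Let $\xi_i=\sum_ae_a\otimes w_{ai}$ be an orthonormal basis of $E$. The matrix $w$ is unitary. The element $\sum_aw_{aj}w_{ai}^*$ is invariant, and taking its trace shows that it equals $\delta_{ij}$. Hence
$$t(\lambda)\xi=\sum_{a,b,i}Y_{ba}\,w_{ai}\,\xi\,w_{bi}^*.$$
Invariance of the $\xi_i$ gives $u_g^*wu_g=gw$, so $\sum_iw_{ai}u_gw_{bi}^*=g_{ab}u_g$. Thus $t(\lambda)$ acts on the $u_g$-component of $\xi$ as $\sum Y_{ba}g_{ab}=t_g(\lambda)$. ∎

The spectral problem for these chains therefore reduces to the standard one for twisted Heisenberg chains.
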